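\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\tr}{\operatorname{tr}}

\title{Strongly hyperbolic systems have symmetric prolongations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a first order system with constant coefficients is strongly hyperbolic if and only if finitely many scalar derivatives of its unknown satisfy a symmetric hyperbolic system. No assumption is made on the multiplicities of the characteristics, and the propagation speeds can be preserved up to an arbitrarily small error.
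\end{abstract}

\maketitle

\section{Introduction and Notation}
In this paper a {\sl pencil} is a matrix of linear forms $A(\xi)=\sum_{j=1}^n\xi_jA_j$ with $A_j\in\Mat_N(\bC)$. It defines the system
\begin{equation}\label{System}
\partial_tu+\sum_{j=1}^nA_j\partial_ju=0 .
\end{equation}
The pencil, or the system, is {\sl strongly hyperbolic} if $\sup_{\xi\in\bR^n}\Vert e^{iA(\xi)}\Vert<\infty$, i.e. if the Cauchy problem is well posed in $L^2$ (see \cite{Kr}, \cite{St}, \cite{Me}).

The basic examples are the {\sl symmetric hyperbolic} systems of Friedrichs \cite{Fr},
\begin{equation}\label{Symmetric}
S_0\partial_tU+\sum_{j=1}^nS_j\partial_jU=0,
\end{equation}
where the $S_j$ are Hermitian and $S_0>0$. They have a positive local energy density, and their theory follows from integration by parts. A strongly hyperbolic system need not be symmetric in any basis (see \cite{La}). The Kreiss matrix theorem \cite{Kr} gives it only a nonlocal energy, defined by a Fourier multiplier which in general cannot be chosen continuous on the unit sphere.

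One can try to recover symmetry by taking derivatives of $u$ as new unknowns. For scalar equations which are hyperbolic in the sense of Petrovski\u\i, the reduction to a symmetric system is one of the two problems studied in Godunov's seminar from the 1970s on (see \cite{God}, \cite{Gor}). For systems with arbitrary multiplicities, and with derivatives of any order allowed, the problem reads as follows.

\begin{question}\label{qMain}
Can every strongly hyperbolic system be reduced to a symmetric hyperbolic one by differentiation?
\end{question}

The positive results known to us concern either two space variables or simple characteristics. Godunov and Kostin \cite{G--K} treated scalar equations in two space variables. In any dimension, Kummer \cite{Ku} proved that a strictly hyperbolic polynomial divides the determinant of the symbol of a symmetric hyperbolic system. Kummer and Netzer \cite{K--N} recently proved that its hyperbolicity cone is the cone of such a system. Strict hyperbolicity excludes the multiple characteristics which are responsible for the discontinuities of Kreiss' multiplier.

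To make Question \ref{qMain} precise, let $p=(p_1,\dots,p_m)^t$ be a column of $m\ge1$ linearly independent real forms in $\xi$ of the same degree. We call {\sl symmetric prolongation} of $A$ such a column together with Hermitian matrices $S_0>0,S_1,\dots,S_n$ of size $mN$ satisfying
\begin{equation}\label{Prolongation}
\sum_{j=1}^n\xi_jS_j\,\big(p(\xi)\otimes I_N\big)=S_0\,\big(p(\xi)\otimes A(\xi)\big).
\end{equation}
If $u$ solves System \eqref{System}, then $U:=(p_1(\partial)u,\dots,p_m(\partial)u)$ solves System \eqref{Symmetric}. The map $u\mapsto U$ is injective on each Sobolev space $H^s(\bR^n)$. Our main result answers Question \ref{qMain}.

\begin{theorem}\label{tMain}
A pencil is strongly hyperbolic if and only if it has a symmetric prolongation. If the pencil is real, then the matrices $S_j$ can be chosen real.
\end{theorem}

A prolongation has additional characteristics, and one would like them not to travel faster than the original ones. Let $A$ be a pencil with {\sl real spectrum}, i.e. such that $A(\xi)$ has real eigenvalues for each $\xi\in\bR^n$, and let $\ell_A(\xi)$ be the largest of them. The {\sl velocity set} of $A$ is
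$$
V(A):=\{\,v\in\bR^n\ \vert\ v\cdot\nu\le\ell_A(\nu)\text{ for all }\nu\in\bR^n\,\}.
$$
The velocity set of a prolongation is the one of $\sum\xi_jS_0^{-1}S_j$. It contains $V(A)$ by Equality \eqref{Prolongation}.

\begin{theorem}\label{tSpeed}
Let $A$ be a strongly hyperbolic pencil. For each neighbourhood of $V(A)$ there is a symmetric prolongation of $A$, real if $A$ is real, whose velocity set lies in that neighbourhood.
\end{theorem}

In particular the multiplier in the Kreiss matrix theorem can be taken to be a rational function of $\xi$ (see Corollary \ref{cKreiss}). The forms $p_a$ must be adapted to the system: taking all the derivatives of a given order may fail, however large the order is (see Example \ref{eZeros}).

The proof has two steps. We first solve a two--point version of Equality \eqref{Prolongation} at each place of the function field of $\bP^{n-1}$. For this we separate the eigenvalues by blowing up, following Kurdyka and Paunescu \cite{K--P}. We keep track of differences $f\otimes1-1\otimes f$ by the computation which relates blow ups to strict closures in Lipman's work on Arf rings \cite{Li}. We then glue the local solutions by means of Quillen's theorem on Hermitian forms. The use of such positivity theorems for constructing definite determinantal representations comes from \cite{Ku} and \cite{G--K--V--W}.

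Section \ref{sGeneral} collects the results that we quote. Section \ref{sLocal} contains the local construction. Theorems \ref{tMain} and \ref{tSpeed} are proved in Section \ref{sGlobal}, and Section \ref{sExamples} contains a corollary and an example.

\section{General results}\label{sGeneral}
If a pencil $A$ has real spectrum, then $\det(\tau-A(\xi))$ is a hyperbolic polynomial whose open hyperbolicity cone is $\{\tau>\ell_A(\xi)\}$. Thus the following classical facts apply.

\begin{theorem}\label{tGarding}
Let $A$ be a pencil with real spectrum and eigenvalues $\lambda_1\le\dots\le\lambda_N=\ell_A$. For $\xi,\nu\in\bR^n$ the following assertions hold.
\begin{enumerate}
\item $\lambda_k(\xi+\nu)\le\lambda_k(\xi)+\ell_A(\nu)$ for each $k$.
\item Each eigenvalue $\mu$ of $A(\xi+i\nu)$ satisfies $\operatorname{Im}\mu\le\ell_A(\nu)$.
\end{enumerate}
\end{theorem}
\begin{proof}
See \cite{Ga} and \cite{La}.
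\end{proof}

In particular $\ell_A$ is convex, and it is the support function of the compact convex set $V(A)$.

\begin{corollary}\label{cGarding}
Let $A$ be a pencil with real spectrum.
\begin{enumerate}
\item Let $\Lambda$ be a differentiable function on an open subset of $\bR^n$ such that $\Lambda(\xi)$ is always an eigenvalue of $A(\xi)$. Then the gradient of $\Lambda$ lies in $V(A)$.
\item If $\zeta\in\bC^n$, then each eigenvalue of $A(\zeta)$ equals $\sum v_j\zeta_j$ for some $v\in V(A)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Given $\xi$ and $\nu$, there is $k$ with $\Lambda(\xi+s\nu)=\lambda_k(\xi+s\nu)$ for a sequence $s\to0^+$, hence also for $s=0$. Thus the derivative of $\Lambda$ in the direction $\nu$ is at most $\ell_A(\nu)$.

If $\mu$ is an eigenvalue of $A(\zeta)$ and $c\in\bC$, then
$$
\operatorname{Im}(c\mu)\le\ell_A(\operatorname{Im}(c\zeta))=\max_{v\in V(A)}\operatorname{Im}\Big(c\sum v_j\zeta_j\Big).
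$$
So no line separates $\mu$ from the compact convex set $\{\sum v_j\zeta_j\ \vert\ v\in V(A)\}$.
\end{proof}

We need Hironaka's principalization theorem in the following form.

\begin{theorem}\label{tHironaka}
Let $J_0$ be a non--zero ideal sheaf on a smooth irreducible real variety $Y_0$. There are blow ups $Y_{i+1}\to Y_i$, $0\le i<r$, with smooth centres $Z_i$ and exceptional divisors $E_{i+1}$, and ideal sheaves $J_i$ on $Y_i$, such that $J_i$ vanishes on $Z_i$,
$$
J_i\,\cO_{Y_{i+1}}=J_{i+1}\,\cO_{Y_{i+1}}(-E_{i+1}),
$$
and $J_r=\cO_{Y_r}$. Centres of codimension $1$ are allowed.
\end{theorem}
\begin{proof}
This is order reduction for the marked ideal $(J_0,1)$: see \cite[Theorem 3.69]{Ko}.
\end{proof}

For $z\in\bC^m$ let $z^{[d]}$ be the column of the monomials of degree $d$ in $z$. Consider a Hermitian $N\times N$ matrix $M(z)$ whose entries are polynomials of bidegree $(d,d)$ in $(z,\overline z)$. It can be written uniquely as $(z^{[d]}\otimes I_N)^*G(z^{[d]}\otimes I_N)$. We call the Hermitian matrix $G$ its {\sl coefficient matrix}.

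\begin{theorem}\label{tQuillen}
If $M(z)>0$ for each $z\ne0$, then the coefficient matrix of $\vert z\vert^{2s}M(z)$ is positive definite for all $s\gg0$.
\end{theorem}
\begin{proof}
It is positive semidefinite for $s\gg0$ by \cite{C--DA}, which extends \cite{Qu} to matrices. Definiteness follows by applying this to $M(z)-\varepsilon\vert z\vert^{2d}I_N$ for a small $\varepsilon>0$.
\end{proof}

Let $K=(K_0,\dots,K_n)$ be a tuple of Hermitian matrices of the same size with $K_0>0$. Its {\sl numerical range} is the compact set
$$
\left\{\,\Big(\frac{z^*K_1z}{z^*K_0z},\dots,\frac{z^*K_nz}{z^*K_0z}\Big)\ \Big\vert\ z\ne0\,\right\}\subseteq\bR^n .
$$
The convex hull of this set is the velocity set of $\sum\xi_jK_0^{-1}K_j$, because the two sets have the same support function.

If $\Omega\subseteq\bR^n$ is open and convex, then we call a tuple {\sl $\Omega$--positive} if it is Hermitian, $K_0>0$ and its numerical range lies in $\Omega$. The $\Omega$--positive tuples form an open convex cone in the space of Hermitian tuples. They are stable under direct sums, under complex conjugation, and under $K_j\mapsto G^*K_jG$ for injective $G$.

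\section{Fluxes at a place}\label{sLocal}
In this section $A$ is a strongly hyperbolic pencil and $\Omega$ is an open convex neighbourhood of $V(A)$.

Let $\bF$ be the function field of $\bP^{n-1}_\bC$. By a {\sl place} we mean a place $\rho\colon\bF\to\bC\cup\{\infty\}$ which is the identity on $\bC$. We fix one, with valuation ring $R$. After renumbering, all the ratios $\xi_j/\xi_1$ lie in $R$, and we normalize $\xi_1=1$. Let $O$ be the henselization of $R$. It is a valuation ring, flat over $R$, and $\rho$ extends to its residue map $O\to\bC$.

We denote by $\overline O$ the ring $O$ with the conjugate structure of $\bC$--algebra. Let $T$ be the localization of $O\otimes_\bC\overline O$ at the kernel of $f\otimes\overline g\mapsto\rho(f)\overline{\rho(g)}$. The {\sl value} of an element of $T$ is its residue in $\bC$. For $f\in O$ we set
$$
f':=f\otimes1,\qquad f'':=1\otimes\overline f,\qquad\Delta f:=f'-f''.
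$$
For a matrix $X$ over $O$ we define $X'$ entrywise, and $X''$ entrywise followed by transposition. Thus the values of $X'$ and $X''$ are $\rho(X)$ and $\rho(X)^*$.

A {\sl flux} of $X\in\Mat_k(O)$ is a tuple $(K_0,\dots,K_n)$ in $\Mat_k(T)$ such that
\begin{equation}\label{Flux}
K_0X'=\sum_{j=1}^n\xi_j'K_j,\qquad X''K_0=\sum_{j=1}^n\xi_j''K_j .
\end{equation}
It is {\sl positive} if its value is $\Omega$--positive. The existence of a positive flux is preserved by direct sums. It is also preserved by conjugation: if $P\in GL_k(O)$, then $(P''K_jP')_j$ is a flux of $P^{-1}XP$.

The aim of this section is the following result.

\begin{proposition}\label{pLocal}
The matrix $A(\xi)\in\Mat_N(O)$ has a positive flux.
\end{proposition}

We start with the construction which applies when $\rho$ points in a non--real direction.

\begin{lemma}\label{lComplex}
Let $w_1=1,w_2,\dots,w_c\in O$ be such that $\zeta:=\rho(w)\notin\bR^c$. Let $C_1,\dots,C_c\in\Mat_k(O)$ be such that the pencil $\widehat C(\eta):=\sum\eta_a\rho(C_a)$ has real spectrum, and set $C:=\sum w_aC_a$.

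For each open convex neighbourhood $\Omega_1$ of $V(\widehat C)$ there is a tuple $(L_0,\dots,L_c)$ in $\Mat_k(T)$ with $\Omega_1$--positive value such that
$$
L_0C'=\sum_{a=1}^c w_a'L_a,\qquad C''L_0=\sum_{a=1}^c w_a''L_a .
$$
\end{lemma}
\begin{proof}
We can assume $\zeta_2\notin\bR$. By Corollary \ref{cGarding} the eigenvalues of $\widehat C(\zeta)$ are $\sum_ar_{ia}\zeta_a$ for some $r_1,\dots,r_k\in V(\widehat C)$. Let $D_a:=\operatorname{diag}(r_{1a},\dots,r_{ka})$. The numerical range of $(I,D_1,\dots,D_c)$ lies in $V(\widehat C)$. After a constant change of basis $\widehat C(\zeta)=\sum\zeta_aD_a+E$, where $E$ is strictly triangular and as small as we please.

Set $L_0:=I$ and $L_a:=D_a$ for $a\ge3$. The two required equalities become a linear system for $L_1$ and $L_2$ whose determinant $w_2''-w_2'$ is a unit of $T$. Thus it has a unique solution.

Taking adjoints interchanges the two equations satisfied by the values of $L_1$ and $L_2$, so these values are Hermitian. They differ from $D_1$ and $D_2$ by at most a fixed multiple of $\Vert E\Vert$, whence the statement.
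\end{proof}

We now set up the induction for real directions. A {\sl chart} consists of a smooth irreducible affine real variety $Y$, dominant and generically finite over $\bA^{n-1}_\bR$, and an embedding $\bR[Y]\subseteq O$ extending the one of $\bR[\xi_2,\dots,\xi_n]$. We require that $\rho$ restricts on $\bR[Y]$ to the evaluation at a real point $y$, the {\sl centre}. A chart can be replaced by any affine neighbourhood of its centre. Since $Y$ is smooth, each proper Zariski closed subset is nowhere dense in $Y(\bR)$.

Let $T_Y$ be the local ring of $Y\times Y$ at $(y,y)$. For $f\in\bR[Y]$ we write $f'$, $f''$ also for its two pull backs to $T_Y$, and $\Delta f$ for their difference. This is compatible with the natural local homomorphism $T_Y\to T$. Let
$$
\mathfrak a_Y:=(\Delta\xi_2,\dots,\Delta\xi_n)\subseteq T_Y .
$$

We call $f\in\bR[Y]$ {\sl admissible} if $\Delta f\in\mathfrak a_Y$. In this case write $\Delta f=\sum_{j\ge2}\varphi_j\Delta\xi_j$ and set $\varphi_1:=f'-\sum_{j\ge2}\varphi_j\xi_j'$. Then
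\begin{equation}\label{Scalar}
f'=\sum_{j=1}^n\varphi_j\xi_j',\qquad f''=\sum_{j=1}^n\varphi_j\xi_j''.
\end{equation}
On the locus where $Y\to\bA^{n-1}_\bR$ is \'etale, define
$$
\nabla f:=\Big(f-\sum_{j\ge2}\xi_j\frac{\partial f}{\partial\xi_j},\ \frac{\partial f}{\partial\xi_2},\dots,\frac{\partial f}{\partial\xi_n}\Big).
$$
This is the gradient of the extension of $f$ which is homogeneous of degree $1$. Differentiating the expression of $\Delta f$ in the first variable, we see that $\nabla f$ is the restriction of $(\varphi_1,\dots,\varphi_n)$ to the diagonal. Therefore, if $f$ is admissible, then $\nabla f$ is regular at $y$ and $\nabla f(y)$ is the value of $(\varphi_1,\dots,\varphi_n)$.

A {\sl block} of size $k$ on a chart $Y$ is a triple $(f,g,B)$, with $f,g\in\bR[Y]$, $g\ne0$ and $B\in\Mat_k(\bC[Y])$, satisfying the following conditions.
\begin{enumerate}
\item[(a)] The function $f$ and all the elements of $g\,\bR[Y]$ are admissible.
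\item[(b)] The matrices $e^{isB(x)}$ are uniformly bounded for $s\in\bR$ and $x\in Y(\bR)$ near $y$.
\item[(c)] For such $x$, the eigenvalues of $(fI+gB)(x)$ are eigenvalues of $A(\xi(x))$.
\end{enumerate}
We have
\begin{equation}\label{Leibniz}
\Delta(gh)=g'\Delta h+h''\Delta g .
\end{equation}
Hence (a) means that $f$ and $g$ are admissible and that $g'$ multiplies the ideal of the diagonal of $T_Y$ into $\mathfrak a_Y$. By (b), the matrix $B(x)$ is diagonalizable with real eigenvalues for real $x$ near $y$. In particular its characteristic polynomial has coefficients in $\bR[Y]$.

The next lemma controls the velocities.

\begin{lemma}\label{lSpeed}
Let $(f,g,B)$ be a block. Assume that $B=\sum_{a=1}^cw_aB_a$, where $w_1,\dots,w_c\in\bR[Y]$ are part of a regular system of parameters at $y$ and $B_a\in\Mat_k(\bC[Y])$.

Then $\widehat B(\eta):=\sum\eta_aB_a(y)$ has real spectrum, and the affine map
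$$
\alpha\colon\bR^c\longrightarrow\bR^n,\qquad\alpha(r):=\nabla f(y)+\sum_{a=1}^cr_a\nabla(gw_a)(y),
$$
sends $V(\widehat B)$ into $V(A)$.
\end{lemma}
\begin{proof}
If $x(s)$ is a real curve through $y$ with $w(x(s))=s\eta+o(s)$, then
\begin{equation}\label{Tangent}
B(x(s))=s\widehat B(\eta)+o(s).
\end{equation}
Thus $\widehat B$ has real spectrum. Fix $\nu\in\bR^n$ and set
$$
\eta_a:=\nu\cdot\nabla(gw_a)(y),\qquad\kappa:=\ell_A(\nu)-\nu\cdot\nabla f(y).
$$
We have to prove that $\ell_{\widehat B}(\eta)\le\kappa$.

The rational vector field $D:=g\sum_{j\ge2}(\nu_j-\nu_1\xi_j)\,\partial/\partial\xi_j$ on $Y$ satisfies
\begin{equation}\label{Field}
\nu\cdot\nabla(gh)=h\,(\nu\cdot\nabla g)+Dh .
\end{equation}
By (a), $Dh$ is regular at $y$ for each $h\in\bR[Y]$. Hence $D$ is regular at $y$, and $Dw_a(y)=\eta_a$.

Let $\lambda(x)$ be the largest eigenvalue of $B(x)$, for real $x$ near $y$. It is continuous, it vanishes at $y$, and it is analytic outside a proper Zariski closed subset $\Sigma$. We enlarge $\Sigma$ so that it contains the locus where $Y\to\bA^{n-1}_\bR$ is not \'etale. By (c) and Corollary \ref{cGarding} we have $\nabla(f+g\lambda)\in V(A)$ outside $\Sigma$. Equality \eqref{Field} then gives
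$$
D\lambda\le\ell_A(\nu)-\nu\cdot\nabla f-\lambda\,(\nu\cdot\nabla g).
$$
So for each $\varepsilon>0$ we have $D\lambda\le\kappa+\varepsilon$ outside $\Sigma$ in a neighbourhood of $y$.

An integral curve of $D$ is analytic, so it meets $\Sigma$ in a discrete set if it starts at a point $x\notin\Sigma$. It follows that
$$
\lambda(\exp(sD)x)\le\lambda(x)+s(\kappa+\varepsilon)
$$
for $x\notin\Sigma$ near $y$ and small $s\ge0$. By continuity this also holds for $x=y$. Dividing by $s$ and using Equality \eqref{Tangent} we obtain $\ell_{\widehat B}(\eta)\le\kappa+\varepsilon$.
\end{proof}

\begin{lemma}\label{lBlock}
If $(f,g,B)$ is a block, then $fI+gB$ has a positive flux.
\end{lemma}
\begin{proof}
We argue by induction on the size $k$. Replacing $f$ with $f+g\tr(B)/k$ and $B$ with its traceless part, we can assume $\tr(B)=0$. Let $\varphi_j$ be as in Equalities \eqref{Scalar}.

If $B=0$, as is the case when $k=1$, then $(I,\varphi_1I,\dots,\varphi_nI)$ is a flux. It is positive, because $\nabla f(y)\in V(A)$ by (c), Corollary \ref{cGarding} and continuity.

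Assume $B\ne0$. Let $J_0\subseteq\bR[Y]$ be the ideal generated by the real and imaginary parts of the entries of $B$. We use a second induction, on the number $r$ of blow ups in a sequence given by Theorem \ref{tHironaka}.

\smallskip
{\it Case 1: $B(y)\ne0$.} This includes the case $r=0$. The matrix $B(y)$ is diagonalizable and traceless, so it has at least two distinct real eigenvalues. Hence there is an irreducible \'etale neighbourhood $(Y_1,y_1)$ of $(Y,y)$, with $y_1$ real, on which the characteristic polynomial of $B$ is a product of two coprime monic factors of positive degree. After shrinking $Y_1$ we have $B=P^{-1}(B^{(1)}\oplus B^{(2)})P$ with $P\in GL_k(\bC[Y_1])$.

Since $O$ is henselian, the embedding of $\bR[Y]$ extends to a homomorphism $\bR[Y_1]\to O$ with centre $y_1$. It is injective because $\bR[Y_1]$ is algebraic over $\bR[Y]$. Thus $Y_1$ is a chart.

The ideal of the diagonal of $T_{Y_1}$ is generated by the differences $\Delta h$, where $h$ runs through a regular system of parameters at $y_1$. Such a system can be taken in $\bR[Y]$, so (a) holds on $Y_1$. Conditions (b) and (c) pass to $B^{(1)}$ and $B^{(2)}$. Therefore the triples $(f,g,B^{(i)})$ are blocks of smaller size, and we conclude by induction.

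\smallskip
Assume from now on that $B(y)=0$. Shrinking $Y$, we can discard the initial blow ups whose centres miss $y$. So we can assume that $y\in Z_0$ and that the ideal of $Z_0$ is generated by a part $w_1,\dots,w_c$ of a regular system of parameters at $y$. Since $J_0$ vanishes on $Z_0$, we can write $B=\sum w_aB_a$. Since $O$ is a valuation ring, we can assume that all the ratios $w_a/w_1$ lie in $O$.

\smallskip
{\it Case 2: all the numbers $\rho(w_a/w_1)$ are real.} The algebra $\bR[Y][w_2/w_1,\dots,w_c/w_1]$ defines an open subset $Y_1$ of the blow up of $Z_0$, and $Y_1$ is a chart. We claim that $(f,gw_1,B/w_1)$ is a block on $Y_1$.

The functions $f$ and $g_1:=gw_1$ are admissible, and $g_1'\Delta h\in\mathfrak a_{Y_1}$ for each $h\in\bR[Y]$. For $h=w_a/w_1$, Equality \eqref{Leibniz} yields
$$
g_1'\Delta h=\Delta(gw_a)-h''\Delta g_1\in\mathfrak a_{Y_1}.
$$
These functions $h$ generate the algebra $\bR[Y_1]$, so (a) holds. The bound in (b) holds for $B/w_1$ at the real points near the centre where $w_1\ne0$, because $s$ is arbitrary. It extends to the other ones by continuity. Condition (c) concerns the unchanged matrix $fI+gB$. The claim is proved.

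The matrix $B/w_1$ is traceless and its ideal is $J_1$, so we conclude by induction on $r$.

\smallskip
{\it Case 3: some $\rho(w_a/w_1)$ is not real.} Let $\alpha$ be as in Lemma \ref{lSpeed}. We apply Lemma \ref{lComplex} to the elements $w_a/w_1$, the matrices $B_a$ and the neighbourhood $\Omega_1:=\alpha^{-1}(\Omega)$ of $V(\widehat B)$. Multiplying its two equalities by $w_1'$ and $w_1''$ respectively, we get
$$
L_0B'=\sum w_a'L_a,\qquad B''L_0=\sum w_a''L_a .
$$
Let $\psi_{a1},\dots,\psi_{an}$ be the coefficients in Equalities \eqref{Scalar} for the admissible function $gw_a$, and set
$$
K_0:=L_0,\qquad K_j:=\varphi_jL_0+\sum_{a=1}^c\psi_{aj}L_a .
$$
Then
$$
\sum_j\xi_j'K_j=f'L_0+g'\sum_a w_a'L_a=K_0(fI+gB)',
$$
and the second Equality \eqref{Flux} follows in the same way. The value of $K$ is Hermitian, and its numerical range is the image under $\alpha$ of the numerical range of the value of $L$. Thus $K$ is a positive flux.
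\end{proof}

\noindent{\it Proof of Proposition \ref{pLocal}.}
If $\rho(\xi)\notin\bR^n$, then we apply Lemma \ref{lComplex} with $w=\xi$ and $C_j=A_j$. Otherwise $\bA^{n-1}_\bR$ is a chart on which all the functions are admissible. Since $A$ is strongly hyperbolic, $(0,1,A)$ is a block, and we apply Lemma \ref{lBlock}.
\qed

\section{Symmetric prolongations}\label{sGlobal}
In this section we glue the fluxes found above.

The ring $\bF\otimes_\bC\overline\bF$ has a conjugate--linear involution $*$ which interchanges $f'$ and $f''$. We extend it to matrices by transposition. We call {\sl kernel} a tuple $(K_0,\dots,K_n)$ of $*$--invariant $N\times N$ matrices over this ring such that
\begin{equation}\label{Kernel}
K_0\,A(\xi/\xi_1)'=\sum_{j=1}^n(\xi_j/\xi_1)'K_j .
\end{equation}
This condition does not depend on the coordinate by which we divide. Kernels are stable under sums and under multiplication by $*$--invariant scalars.

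\medbreak
\noindent{\it Proof of Theorem \ref{tSpeed}.}
We can assume that the given neighbourhood $\Omega$ is the interior of a convex polytope. Then a Hermitian tuple is $\Omega$--positive if and only if finitely many fixed real linear combinations of its members are positive definite.

\smallskip
{\it Step 1: one kernel for each place.} Fix a place $\rho$ and use the notation of Section \ref{sLocal}. For $X=A(\xi)$, Equalities \eqref{Flux} are homogeneous linear equations with coefficients in $R\otimes_\bC\overline R$, and $T$ is flat over this ring. Hence the flux given by Proposition \ref{pLocal} is a $T$--linear combination of fluxes with entries in $R\otimes_\bC\overline R$. Replacing the coefficients of the combination by their values, we obtain a positive flux with entries in $R\otimes_\bC\overline R$.

The involution $*$ interchanges the two Equalities \eqref{Flux}, so averaging gives a kernel with the same value. Thus there are a finite dimensional subspace $W_\rho\subseteq R$ containing $1$ and a kernel $K^\rho$, with entries in $W_\rho\otimes\overline W_\rho$, whose value at $\rho$ is $\Omega$--positive.

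\smallskip
{\it Step 2: reduction to a projective variety.} The places form a closed subset of the product $\bP^1(\bC)^{\bF}$, hence a compact space. The places which are finite on $W_\rho$ and at which $K^\rho$ has an $\Omega$--positive value form an open neighbourhood of $\rho$. We choose a finite subcover, with data $(W_i,K^i)$.

Let $W_i^c\subseteq\bF$ be obtained from $W_i$ by conjugating the coefficients, and let $W$ be the span of the product $\prod_iW_iW_i^c$. The space $W$ has a basis $q=(q_1,\dots,q_e)^t$ of real rational functions. Let $Z\subseteq\bP^{e-1}(\bC)$ be the closure of the image of the rational map defined by $q$.

Let $M=(M_0,\dots,M_n)$ be a tuple of Hermitian $N\times N$ matrices of polynomials of bidegree $(d,d)$ in $(z,\overline z)$, where $z\in\bC^e$. We say that $M$ is {\sl conserved} if the substitution $z_a=q_a'$, $\overline z_a=q_a''$ turns it into a kernel. We claim that for each $[z]\in Z$ there is a conserved tuple of bidegree $(1,1)$ which is $\Omega$--positive at $z$.

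Indeed, $[z]$ is the centre of some place $\rho$. Say that $\rho$ lies in the $i$--th open set of the cover. In each factor of $\prod_lW_lW_l^c$ choose an element of minimal valuation at $\rho$, taking $1$ in the factor $W_i$, and let $h$ be the product of these elements. Then $\rho(q/h)$ is a finite non--zero multiple of $z$, and $hW_i\subseteq W$. The kernel $h'h''K^i$ has entries in $W\otimes\overline W$, so it comes from a conserved tuple $M$ of bidegree $(1,1)$. Moreover $M(\rho(q/h))$ is the value of $K^i$ at $\rho$. This proves the claim.

\smallskip
{\it Step 3: positivity everywhere.} By the claim and the compactness of $Z$, there are finitely many conserved tuples $M^l$ and a continuous partition of unity $(\theta_l)$ on $Z$ such that $\sum\theta_l([z])M^l(z)$ is $\Omega$--positive for each $[z]\in Z$.

By the Stone--Weierstrass theorem each $\theta_l$ is a uniform limit of quotients $\Theta_l(z)/\vert z\vert^{2d}$, where $\Theta_l$ is a real valued polynomial of bidegree $(d,d)$. For sufficiently close approximations with a common $d$, the conserved tuple $M:=\sum\Theta_lM^l$ is $\Omega$--positive over $Z$.

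After multiplying $M$ by a power of $\vert z\vert^2$, we can assume that it has bidegree $(d,d)$ and that $Z$ is the zero locus of forms $h_1,\dots,h_b$ of degree $d$. Choose $v\in\Omega$. For $\gamma>0$ the tuple
$$
M(z)+\gamma\sum_{l=1}^b\vert h_l(z)\vert^2\,(I,v_1I,\dots,v_nI)
$$
is conserved, because $h_l(q)=0$. It is $\Omega$--positive over a neighbourhood of $Z$ which does not depend on $\gamma$. For $\gamma\gg0$ it is also $\Omega$--positive over the compact complement of this neighbourhood.

\smallskip
{\it Step 4: the prolongation.} We apply Theorem \ref{tQuillen} to the finitely many linear combinations which define $\Omega$--positivity. After a further multiplication by a power of $\vert z\vert^2$ we obtain a conserved tuple, of bidegree $(d,d)$ say, whose tuple of coefficient matrices $(G_0,\dots,G_n)$ is $\Omega$--positive.

Let the column $p$ be a basis of the real span of the entries of $q^{[d]}$. Then $q^{[d]}=Ep$ for an injective real matrix $E$. The tuple
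$$
S_j:=(E\otimes I)^*G_j(E\otimes I)
$$
is $\Omega$--positive. With $\xi_1=1$, Equality \eqref{Kernel} reads
$$
(p\otimes I)''\,\Big(S_0(p\otimes A(\xi))-\sum_{j=1}^n\xi_jS_j(p\otimes I)\Big)'=0 .
$$
The entries of $p$ are linearly independent over $\bC$, so the second factor vanishes. Clearing the denominators of $p$ and homogenizing, we get Equality \eqref{Prolongation}. The velocity set of this prolongation lies in $\Omega$, being the convex hull of the numerical range of $(S_0,\dots,S_n)$.

If $A$ is real, then the conjugate tuple is also $\Omega$--positive and satisfies Equality \eqref{Prolongation}. So we can replace each $S_j$ by its real part.
\qed
\medbreak

\noindent{\it Proof of Theorem \ref{tMain}.}
Theorem \ref{tSpeed} gives one implication and the assertion on real pencils.

Conversely, assume Equality \eqref{Prolongation} and let $\widetilde A(\xi):=\sum\xi_jS_0^{-1}S_j$. For $\xi\in\bR^n$ and $z\in\bC^N$ we have
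$$
e^{i\widetilde A(\xi)}\big(p(\xi)\otimes z\big)=p(\xi)\otimes e^{iA(\xi)}z,
$$
and $e^{i\widetilde A(\xi)}$ preserves the Hermitian form $S_0$. Hence $\Vert e^{iA(\xi)}\Vert^2\le\Vert S_0\Vert\,\Vert S_0^{-1}\Vert$ whenever $p(\xi)\ne0$. By continuity the bound holds for each $\xi$.
\qed

\section{Consequences and examples}\label{sExamples}
We first record the rational form of the Kreiss matrix theorem announced in the introduction.

\begin{corollary}\label{cKreiss}
Let $A$ be a strongly hyperbolic pencil. There are a Hermitian matrix $H(\xi)$ of forms, a non--zero sum of squares of real forms $\sigma(\xi)$ and a constant $C$ such that $H(\xi)A(\xi)$ is Hermitian and
$$
C^{-1}\sigma(\xi)I\le H(\xi)\le C\sigma(\xi)I
$$
for each $\xi\in\bR^n$.
\end{corollary}
\begin{proof}
Take a symmetric prolongation and set $H:=(p\otimes I)^*S_0(p\otimes I)$ and $\sigma:=\sum p_a^2$. By Equality \eqref{Prolongation} we have $HA=(p\otimes I)^*(\sum\xi_jS_j)(p\otimes I)$.
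\end{proof}

The form $\sigma$ cannot always be chosen positive definite, as the following example shows.

\begin{example}\label{eZeros}
Let $n=3$ and $A(\xi):=A^\circ(\xi_1,\xi_2)+\xi_3I$, where
$$
A^\circ(\xi_1,\xi_2):=\begin{pmatrix}\xi_1&\xi_2&\xi_2\\ \xi_2&0&\xi_2\\ 0&\xi_2&-\xi_1\end{pmatrix}.
$$
The characteristic polynomial of $A^\circ$ is $\tau^3-(\xi_1^2+2\xi_2^2)\tau-\xi_2^3$. Its discriminant $4(\xi_1^2+2\xi_2^2)^3-27\xi_2^6$ is positive on the unit circle. Thus $A^\circ$ is uniformly diagonalizable with real eigenvalues, and $A$ is strongly hyperbolic.

Suppose that a symmetric prolongation has $p(0,0,1)\ne0$, and let $H$ be as in the proof above. The matrix $H(s\xi_1,s\xi_2,1)A^\circ(\xi_1,\xi_2)$ is Hermitian for $s\ne0$. Letting $s\to0$, we see that $H_0A_1$ and $H_0A_2$ are Hermitian, where $H_0:=H(0,0,1)>0$.

The first condition forces $H_0$ to be diagonal. Then the $(1,3)$ entry of $H_0A_2$ is positive while the $(3,1)$ entry is zero, a contradiction. So the forms $p_a$ have a common non--trivial real zero in every symmetric prolongation of $A$. In particular they never span all the forms of a given degree.
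\end{example}

\begin{remark}
The operators $p_a(\partial)$ are scalar, so a prolongation is compatible with constant terms of order zero. If $\partial_tu+\sum A_j\partial_ju+Cu=0$, then $U$ solves System \eqref{Symmetric} with the additional term $S_0(I_m\otimes C)U$.
\end{remark}

\begin{remark}
The cokernel $\mathcal M$ of $\tau-A(\xi)^t$ over $\bC[\tau,\xi]$ has a square linear presentation, i.e. it is an Ulrich module supported on the characteristic hypersurface. Definite symmetric presentations correspond to the positive Ulrich sheaves of \cite{K--S}. Transposing Equality \eqref{Prolongation} shows that, if $A$ is real and strongly hyperbolic, then a twist of $(p_1,\dots,p_m)\mathcal M$ is a quotient of an Ulrich module with such a presentation.
\end{remark}

\begin{remark}
The proof gives no bound on the degree of the forms $p_a$. It also does not decide whether the velocity set of the prolongation can be made equal to $V(A)$.
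\end{remark}

\begin{thebibliography}{44}

\bibitem{C--DA}
D.W. Catlin, J.P. D'Angelo: \emph{Positivity conditions for bihomogeneous polynomials}. Math. Res. Lett. \textbf{4} (1997), 555--567.

\bibitem{Fr}
K.O. Friedrichs: \emph{Symmetric hyperbolic linear differential equations}. Comm. Pure Appl. Math. \textbf{7} (1954), 345--392.

\bibitem{Ga}
L. G\aa rding: \emph{An inequality for hyperbolic polynomials}. J. Math. Mech. \textbf{8} (1959), 957--965.

\bibitem{God}
S.K. Godunov: \emph{Energy integrals of equations hyperbolic in the sense of Petrovski\u\i} (Russian). Comment. Math. Univ. Carolin. \textbf{26} (1985), 41--74.

\bibitem{G--K}
S.K. Godunov, V.I. Kostin: \emph{Reduction of a hyperbolic equation to a symmetric hyperbolic system in the case of two space variables}. Siberian Math. J. \textbf{21} (1980), 755--768.

\bibitem{Gor}
V.M. Gordienko: \emph{The works of the S.K. Godunov seminar on hyperbolic equations} (Russian). Sib. \`Elektron. Mat. Izv. \textbf{17} (2020), A59--A67.

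\bibitem{G--K--V--W}
A. Grinshpan, D.S. Kaliuzhnyi-Verbovetskyi, V. Vinnikov, H.J. Woerdeman: \emph{Contractive determinantal representations of stable polynomials on a matrix polyball}. Math. Z. \textbf{283} (2016), 25--37.

\bibitem{Ko}
J. Koll\'ar: \emph{Lectures on resolution of singularities}. Ann. of Math. Stud. 166, Princeton U.P. (2007).

\bibitem{Kr}
H.-O. Kreiss: \emph{\"Uber Matrizen die beschr\"ankte Halbgruppen erzeugen}. Math. Scand. \textbf{7} (1959), 71--80.

\bibitem{Ku}
M. Kummer: \emph{Determinantal representations and B\'ezoutians}. Math. Z. \textbf{285} (2017), 445--459.

\bibitem{K--N}
M. Kummer, T. Netzer: \emph{The generalized Lax conjecture for strictly hyperbolic polynomials}. Available at arXiv:2609.24542.

\bibitem{K--S}
M. Kummer, E. Shamovich: \emph{Real fibered morphisms and Ulrich sheaves}. J. Algebraic Geom. \textbf{29} (2020), 167--198.

\bibitem{K--P}
K. Kurdyka, L. Paunescu: \emph{Hyperbolic polynomials and multiparameter real--analytic perturbation theory}. Duke Math. J. \textbf{141} (2008), 123--149.

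\bibitem{La}
P.D. Lax: \emph{Differential equations, difference equations and matrix theory}. Comm. Pure Appl. Math. \textbf{11} (1958), 175--194.

\bibitem{Li}
J. Lipman: \emph{Stable ideals and Arf rings}. Amer. J. Math. \textbf{93} (1971), 649--685.

\bibitem{Me}
G. M\'etivier: \emph{$L^2$ well--posed Cauchy problems and symmetrizability of first order systems}. J. \'Ec. polytech. Math. \textbf{1} (2014), 39--70.

\bibitem{Qu}
D.G. Quillen: \emph{On the representation of hermitian forms as sums of squares}. Invent. Math. \textbf{5} (1968), 237--242.

\bibitem{St}
G. Strang: \emph{On strong hyperbolicity}. J. Math. Kyoto Univ. \textbf{6} (1967), 397--417.

\end{thebibliography}
\end{document}
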